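\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bG}{\mathbf G}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fp}{\mathfrak p}
\newcommand{\oN}{\overline N}
\newcommand{\eps}{\epsilon}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\Fix}{\operatorname{Fix}}
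\newcommand{\HS}{\mathrm{HS}}

\title{Almost Stationary Measures and Sarnak's Density Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\bG$ be a simply connected absolutely almost simple group over a number field, of any type other than $A_1$. We prove Sarnak's density conjecture for the family of \emph{all} congruence subgroups of $\bG$. In a congruence cover of degree $V$, the representations in a bounded set whose matrix coefficients are no better than $L^p$ have total multiplicity $O(V^{2/p+\eps})$. For non-uniform lattices the bound holds for the cuspidal spectrum. We also prove the corresponding lattice point conjecture. Both results follow from a sharp second moment estimate for arbitrary subsets of the adelic group.

The proof is ergodic-theoretic. Its main input is a \emph{covering theorem}, a quantitative form of the Nevo--Zimmer dichotomy that is meaningful for free actions. We apply it at an auxiliary prime where $\bG$ splits, so the results include real and complex hyperbolic manifolds.
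\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Many questions about an arithmetic lattice $\Gamma<G$ would be settled if $L^2(\Gamma\backslash G)$ were tempered apart from the constants. Often it is not, and where it is expected to be, a proof is usually out of reach. Sarnak and Xue \cite{SX} proposed a substitute: exceptions may exist, but the further they are from being tempered, the fewer of them there should be. For an irreducible unitary representation $\pi$, let $p(\pi)$ be the infimum of the $p\ge2$ for which its $K$-finite matrix coefficients lie in $L^p$.

\begin{conjecture}[Sarnak's density conjecture, as stated in \cite{GK}]\label{conj}
Let $\Gamma$ be a cocompact arithmetic lattice in a simply connected almost simple real group $G$, and let $\mathcal C$ be a precompact subset of the unitary dual. For every congruence subgroup $\Gamma'<\Gamma$ of index $V$ and every $p>2$, the representations $\pi\in\mathcal C$ with $p(\pi)\ge p$ have total multiplicity $O_{\mathcal C,\eps}(V^{2/p+\eps})$ in $L^2(\Gamma'\backslash G)$.
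\end{conjecture}

The exponent interpolates between the trivial representation, which occurs once, and the discrete series, which occur about $V$ times. Through Matsushima's formula it predicts a rate of decay for normalised Betti numbers.

Ergodic theory gives the qualitative version of this decay in higher rank \cite{ABB}. Gekhtman, Machado, Solan and Yifrach \cite{GMSY} ask how fast the decay is. They propose to find out by applying the structure theorem of Nevo and Zimmer \cite{NZ} to measures that are only \emph{almost} stationary. The rates they obtain in that theorem are logarithmic.

We show that this point of view leads to the conjectured power of $V$. Two changes are needed. First, we apply the Nevo--Zimmer theorem at an auxiliary prime, where $\bG$ is split, and leave the archimedean place alone. Second, we read the dichotomy as a statement about the growth of sets. A statement of that kind can be iterated, so a qualitative input at one large scale yields a sharp exponent.

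\begin{theorem}[Informal]
Conjecture~\ref{conj} holds for every $G$ other than $\mathrm{SL}_2(\mathbb R)$ and $\mathrm{SL}_2(\mathbb C)$. For such $G$ it also holds for the cuspidal spectrum of non-uniform lattices.
\end{theorem}

The precise statements are Theorems~\ref{thm:density}, \ref{thm:count} and~\ref{thm:moment}.

\subsection{Context}

Sarnak and Xue \cite{SX} proved their conjecture for principal congruence subgroups in $\mathrm{SL}_2(\mathbb R)$ and $\mathrm{SL}_2(\mathbb C)$; see also Huxley \cite{Hu}. Wide families of type $A_1$ are treated in \cite{FHMM}. Beyond type $A_1$ there are three kinds of results.

The first uses the Kuznetsov formula. It gives the spherical density theorem for certain families in $\mathrm{SL}_n(\mathbb Z)$: the groups $\Gamma_0(q)$ by Blomer \cite{Bl}, and the principal congruence subgroups by Assing and Blomer \cite{AB} and by Assing, Blomer and Nelson \cite{ABN}. The last paper also covers some compact inner forms. Kamber and Lavner \cite{KL} count lattice points directly for two families in $\mathrm{SL}_3(\mathbb Z)$.

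The second uses the endoscopic classification. It concerns cohomological representations of particular classical groups at principal level \cite{MS,DG,EGG}, and sometimes goes beyond the conjectured exponent.

The third applies to all groups and all congruence subgroups, but gives only a power saving \cite{ABB,FL,GK}. A recent positive-kernel approach to spherical density for general real groups is due to Lutsko \cite{Lu}.

We know of no published proof of the conjectured exponent for all congruence subgroups of any group of absolute rank at least two. The argument below uses neither functoriality nor orbital integrals, and it needs no information on the shape of the congruence subgroup.

\subsection{Multiplicities, heights and kernels}\label{ss:setup}

\subsubsection{Setup and conventions}

Throughout, $F$ is a number field with adeles $\A$, and $\bG\subset\mathrm{SL}_n$ is a simply connected absolutely almost simple $F$-group of \emph{absolute rank at least two}. We assume that $G_\infty=\bG(F\otimes\mathbb R)$ is noncompact. Fix a compact open subgroup $U_0<\bG(\A_f)$. For an open subgroup $U\le U_0$ put
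\[
\Gamma_U=\bG(F)\cap U,\qquad \Gamma=\Gamma_{U_0},\qquad V=[U_0:U].
\]
The groups $\Gamma_U$ are the congruence subgroups of $\Gamma$, and $V=[\Gamma:\Gamma_U]$ by strong approximation \cite[Ch.~7]{PR}. Constants may depend on $\bG$ and $U_0$, but never on $U$.

We write $\mult(\pi,U)$ for the multiplicity of $\pi\in\widehat G_\infty$ in the cuspidal part of $L^2(\Gamma_U\backslash G_\infty)$. In the cocompact case this is the whole space. A subset of $\widehat G_\infty$ is \emph{bounded} if its infinitesimal characters are bounded. Precompact sets are bounded.

\subsubsection{Heights and kernels}

Let $X=\bG(F)\backslash\bG(\A)$. We normalise Haar measure, written $|\cdot|$, so that it induces a probability measure $m$ on $X$. The \emph{height} of $g\in\bG(\A)$ is
\[
\|g\|=\prod_v\max\{\|g_v\|_v,\|g_v^{-1}\|_v\}.
\]
Here $\|\cdot\|_v$ is the largest normalised absolute value of an entry if $v$ is finite, and the operator norm raised to the power $[F_v:\mathbb R]$ if $v$ is infinite. The height is proper and submultiplicative. Let $X_Q\subset X$ be the image of $\{\|g\|\le Q\}$. If $X$ is compact, then $X_Q=X$ for large $Q$.

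For a bounded Borel set $\Omega\subset\bG(\A)$, convolution with $1_\Omega$ on $L^2(X)$ has kernel
\[
\cK_\Omega(x,y)=\#\{g\in\Omega:xg=y\}.
\]

\subsection{The main theorems}

\begin{theorem}[Density]\label{thm:density}
Let $\mathcal C\subset\widehat G_\infty$ be bounded and let $\eps>0$. For every $U$ and every $p\ge2$,
\[
\sum_{\pi\in\mathcal C,\ p(\pi)\ge p}\mult(\pi,U)\ll_{\mathcal C,\eps}V^{2/p+\eps}.
\]
\end{theorem}

Let $\kappa:G_\infty\to\overline{\mathfrak a^+}$ be the Cartan projection and $\rho$ the half sum of the positive roots. Let $\Fix_U(\gamma)$ be the number of fixed points of $\gamma$ on $\Gamma/\Gamma_U$.

\begin{theorem}[Counting]\label{thm:count}
For every $U$, every $H\in\overline{\mathfrak a^+}$ and every $\eps>0$,
\[
\sum_{\gamma\in\Gamma,\ \|\kappa(\gamma)-H\|\le1}\Fix_U(\gamma)\ll_\eps (Ve^{\|H\|})^\eps\bigl(e^{2\rho(H)}+Ve^{\rho(H)}\bigr).
\]
\end{theorem}

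For normal subgroups this is the lattice point conjecture of \cite{SX}. In general it is the weak injective radius property conjectured in \cite{GK}. Both theorems come from one inequality. For a finite set $\Sigma$ of places containing the infinite ones, write $G_\Sigma=\prod_{v\in\Sigma}\bG(F_v)$.

\begin{theorem}[Second moment]\label{thm:moment}
Let $Q\ge\max\{2,V\}$. Let $\Omega\subset G_\Sigma U_0$ be a Borel set with $\Omega U=\Omega$, all of whose elements have height at most $Q$. Then
\[
\int_{X_Q}\int_X\cK_\Omega(x,y)^2\,dm(y)\,dm(x)\ll_{\Sigma,\eps}Q^\eps\bigl(|\Omega|+|\Omega|^2\bigr).
\]
\end{theorem}

This is sharp up to $Q^\eps$, because $\cK_\Omega(x,\cdot)$ takes integer values and has mean $|\Omega|$.

\begin{remark}[Scope]
The method does not apply in type $A_1$, and it says nothing about the residual spectrum. The constants are ineffective, since one step is a compactness argument. The proofs of Theorems~\ref{thm:density} and~\ref{thm:count} apply equally to subgroups of bounded index in $\Gamma_U$, because the kernel of a nonnegative function only decreases in a cover. So the ambient lattice in Conjecture~\ref{conj} need not itself be a congruence subgroup.
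\end{remark}

\subsection{Methods: trading fibre size for probability}

Suppose that $|\Omega|$ is slightly less than $1$. For $x\in X$ and $h\in\Omega$, let $n(x,h)$ be the size of the fibre through $h$ of the map $\Omega\to X$, $h\mapsto xh$. Theorem~\ref{thm:moment} says that $n$ has mean at most $Q^\eps$. We use a place $\fp$ at which $\Omega$ is a maximal compact subgroup $K$ of $G=\bG(F_\fp)$. The group $G$ acts on $X$ and commutes with the rest of $\Omega$.

\subsubsection{Typical fibres are small}

Replacing $K$ by a smaller group cuts each fibre into pieces. We show that a typical fibre survives almost intact, one block of $\fp$-adic digits at a time. The reason is that the long root $\mathrm{SL}_2$ acts on $L^2_0(X)$ in a tempered way \cite{Oh}. At a deep enough level all fibres are points, by the product formula. So $n$ is small with probability close to $1$. This does not yet control its mean.

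\subsubsection{A covering theorem}

In any ergodic action of $G$, a $K$-invariant set of measure $\sigma$ covers half of the space once it is moved by all elements of degree at most $\sigma^{-1-\eta}$. This is Theorem~\ref{thm:cover}. If the set grew too slowly, Ces\`aro averaging would give an almost $P$-invariant measure that is neither almost invariant nor compatible with a projective factor.

The use of such averages, and of an entropy pigeonhole over scales, follows \cite{GMSY}. The main theorem of that paper concerns stabilisers, and our action is free. We therefore use the qualitative Nevo--Zimmer theorem, in the version for local fields due to Bader, Boutonnet and Houdayer \cite{BBH}.

\subsubsection{Assembling}

Moving $x$ by an element of degree $D$ divides a fibre by at most $D$. By the covering theorem it multiplies the probability by about $D$. Hence
\[
n\ge N\text{ with probability }\sigma\quad\Longrightarrow\quad n\gtrsim N\sigma\text{ with probability }\tfrac14\quad\Longrightarrow\quad N\sigma\le Q^\eps,
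\]
which bounds the mean. Working at an auxiliary split prime is an idea familiar from Linnik's ergodic method \cite{Li}. The passage from kernels to multiplicities by positivity is that of \cite{SX}.

\subsection{Applications}

\begin{corollary}[Betti numbers]\label{cor:betti}
Suppose that $\Gamma$ is cocompact. Let $p_i$ be the least value of $p(\pi)$ among the $\pi\in\widehat G_\infty$ with nonzero $(\mathfrak g,K_\infty)$-cohomology in degree $i$. Then $b_i(\Gamma_U)\ll_\eps V^{2/p_i+\eps}$. In particular:
\begin{itemize}
\item in real hyperbolic dimension $s\ge4$, we have $b_i\ll V^{2i/(s-1)+\eps}$ for $i<(s-1)/2$;
\item in complex hyperbolic dimension $s\ge2$, we have $b_i\ll V^{i/s+\eps}$ for $i<s$.
\end{itemize}
\end{corollary}

This is immediate from Theorem~\ref{thm:density}, Matsushima's formula and the classification of cohomological representations \cite{BW}.

Theorem~\ref{thm:moment} also controls the finite places, in the level and eigenvalue aspects together. For $g\in G_\Sigma\cap\bG(\A_f)$, let $T_g$ be the operator of averaging over $UgU$.

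\begin{corollary}[Hecke operators]\label{cor:hecke}
Suppose that $\Gamma$ is cocompact, and let $s=\dim G_\infty/K_\infty$. For $T\ge1$, let $E_T$ be the span of the Laplace eigenfunctions on $\Gamma_U\backslash G_\infty/K_\infty$ with eigenvalue at most $T^2$. Then
\[
\bigl\|T_g|_{E_T}\bigr\|_{\HS}^2\ll_{\Sigma,\eps}(VT\|g\|)^\eps\Bigl(1+\frac{VT^s}{\#(UgU/U)}\Bigr).
\]
\end{corollary}

Finally, Golubev and Kamber \cite{GK} show that the weak injective radius property and a spectral gap imply Sarnak's optimal lifting property. By Theorem~\ref{thm:count} and Clozel's theorem \cite{Cl}, optimal lifting therefore holds for every sequence $\Gamma_U$ when $G_\infty$ has one noncompact factor.

\subsection{Organisation of the paper}

Sections~\ref{sec:symbols} and~\ref{sec:notation} contain the notation and the two theorems we import. Section~\ref{sec:cover} proves the covering theorem, and Section~\ref{sec:typical} bounds typical fibres. The two are combined in Section~\ref{sec:moment} to prove Theorem~\ref{thm:moment}. Section~\ref{sec:spectral} deduces the remaining results, using two standard lemmas proved in the appendix.

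\section{Symbols used in the paper}\label{sec:symbols}

\begin{center}
\begin{tabular}{ll}
\hline
Symbol & Meaning\\
\hline
$U$, $V$ & The level and its index.\\
$Q$, $X_Q$ & A bound for heights, and the corresponding part of $X$.\\
$G$, $K$, $P$ & A split $\fp$-adic group, its integral points, a Borel subgroup.\\
$r$, $d$ & The rank and the dimension of $G$.\\
$B_D$ & The elements of $G$ of degree at most $D$.\\
$K_j$, $Z_\ell$ & Congruence subgroups of $K$; balls in the highest root group.\\
$\cH$ & The adelic points of $\bG$ away from $\fp$.\\
$n_J$ & The size of a fibre at level $J$ (Definition~\ref{def:fibre}).\\
\hline
\end{tabular}
\end{center}

\section{Definitions and notation}\label{sec:notation}

\subsection*{The local group}

Let $G$ be the group of points of a split simply connected almost simple group of rank $r\ge2$ and dimension $d$ over a nonarchimedean local field of characteristic zero. Let $\fo$ be the ring of integers, $\varpi$ a uniformiser, and $q$ the order of the residue field. Let $K$ be the group of $\fo$-points of the Chevalley model, and $K_j$ the kernel of reduction modulo $\varpi^j$.

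Fix a split maximal torus $S$ in a Borel subgroup $P$, with simple roots $\Delta$, highest root $\theta$ and root subgroups $u_\beta$. Put $Z_\ell=u_\theta(\varpi^{-\ell}\fo)$. For $\alpha\in\Delta$, let $P_\alpha\supset P$ be the maximal parabolic subgroup whose Levi factor omits $\alpha$, and let $\oN_\alpha$ be the unipotent radical of its opposite.

For a cocharacter $\omega$ put $a_\omega=\omega(\varpi^{-1})$. If $\omega$ is dominant, conjugation by $a_\omega$ maps $\oN_\alpha(\fo)$ into itself.

\begin{definition}[Degree]
For $g\in G$ put $\deg g=[K:K\cap gKg^{-1}]=\#(KgK/K)$, and let $B_D=\{g:\deg g\le D\}$.
\end{definition}

The degree is symmetric and submultiplicative. For dominant $\omega$ it satisfies $\deg a_\omega\asymp\prod_{\beta>0}q^{\langle\beta,\omega\rangle}$. By the Cartan decomposition,
\begin{equation}\label{eq:ball}
\#(B_D/K)\ll D\log^r(2D).
\end{equation}

\subsection*{Decay of matrix coefficients}

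A \emph{$G$-space} $(X,m)$ is a standard Borel space with a Borel action of $G$ preserving a probability measure.

\begin{theorem}[Oh {\cite[Theorem 1.1]{Oh}}]\label{thm:oh}
Let $\phi,\phi'$ be $K$-fixed vectors in a unitary representation of $G$ without nonzero invariant vectors. Then $|\langle g\phi,\phi'\rangle|\le\xi(g)\|\phi\|\|\phi'\|$. Here $\xi$ is bi-$K$-invariant, and for dominant $\omega$
\[
\xi(a_\omega)=C(1+\langle\theta,\omega\rangle)\,q^{-\langle\theta,\omega\rangle/2},
\]
with $C$ depending only on $G$.
\end{theorem}

This is the case of the strongly orthogonal system $\{\theta\}$. Note that $\xi(g)\to0$ as $g\to\infty$.

\begin{lemma}\label{lem:oh}
Let $A$ be a $K$-invariant subset of an ergodic $G$-space.
\begin{enumerate}
\item For $\ell\ge1$ we have $\sum_{u\in Z_\ell/Z_0}m(A\cap uA)\le q^\ell m(A)^2+O(\ell^2m(A))$.
\item For every $\delta>0$ there is $D_1=D_1(G,\delta)$ such that $m(A)\ge\delta$ implies $m(B_{D_1}A)\ge\frac12$.
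\end{enumerate}
\end{lemma}

\begin{proof}
For $K$-invariant sets $A,A'$, Theorem~\ref{thm:oh} gives
\[
|m(gA\cap A')-m(A)m(A')|\le\xi(g)\sqrt{m(A)m(A')}.
\]
If $u\in Z_j\setminus Z_{j-1}$ with $j\ge1$, then $u\in Ka_{j\theta^\vee}K$, so $\xi(u)\ll jq^{-j}$. There are fewer than $q^j$ such cosets, which proves (1). For (2), let $A'$ be the complement of $KgA$. Then $m(A')\le\xi(g)^2/\delta$, and it remains to take $g$ large.
\end{proof}

\subsection*{The Nevo--Zimmer theorem}

\begin{theorem}[\cite{NZ}, {\cite[Theorem C]{BBH}}]\label{thm:nz}
Let $G$ act continuously on a compact metrisable space $W$. Let $\lambda$ be a $P$-invariant probability measure on $W$ such that $\bar\lambda=m_K*\lambda$ is $G$-ergodic, where $m_K$ is the Haar probability on $K$. Then one of the following holds:
\begin{itemize}
\item $\bar\lambda$ is $G$-invariant;
\item for some $\alpha\in\Delta$ there is a $G$-equivariant Borel map to $G/P_\alpha$, defined on an invariant conull set, which sends $\lambda$ to the point mass at the identity coset.
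\end{itemize}
\end{theorem}

To obtain this form, apply \cite[Theorem C]{BBH} to the map $L^\infty(W,\bar\lambda)\to L^\infty(G/P)$ sending $\chi$ to $gP\mapsto\int\chi(gw)\,d\lambda(w)$. Then take a point realisation \cite[Appendix B]{Zi} and project to a maximal parabolic quotient.

\section{A covering theorem for ergodic actions}\label{sec:cover}

\subsection{Statement of main result}

\begin{theorem}[Covering]\label{thm:cover}
For every $\eta>0$ there is $C_\eta\ge1$ with the following property. If $A$ is a $K$-invariant set of positive measure in an ergodic $G$-space and $D\ge C_\eta\,m(A)^{-1-\eta}$, then $m(B_DA)\ge\frac12$.
\end{theorem}

By \eqref{eq:ball} the exponent cannot be improved. It suffices to find almost maximal growth at one bounded scale.

\begin{proposition}\label{prop:step}
For every $\eta\in(0,1)$ there are $\delta>0$ and $D_0$ with the following property. If $A$ is a $K$-invariant set in an ergodic $G$-space and $0<m(A)\le\delta$, then $m(B_DA)\ge D^{1-\eta}m(A)$ for some $D\in[2,D_0]$.
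\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
Replace $A$ by the $K$-invariant set $B_DA$ given by the proposition, and repeat until the measure exceeds $\delta$. The product of the values of $D$ used is at most $m(A)^{-1/(1-\eta)}$. Now apply Lemma~\ref{lem:oh}(2), use $B_DB_{D'}\subset B_{DD'}$, and rename $\eta$.
\end{proof}

\subsection{Proof of the proposition}

\begin{remark}[Idea of the proof]
Slow growth along the ray attached to $\alpha$ means that translates of $A$ along this ray recur in directions transverse to $P_\alpha$. We arrange for this to happen for all $\alpha$ at once, for a single almost $P$-invariant measure. This rules out every projective factor in the limit, while Theorem~\ref{thm:oh} rules out invariance.
\end{remark}

Suppose that the proposition fails for some $\eta$. For $\alpha\in\Delta$ choose a cocharacter $\omega_\alpha$ that is positive on $\alpha$ and vanishes on the other simple roots. Choose a set $\mathcal R\ni0$ of dominant representatives for the cocharacters modulo $\bigoplus\mathbb Z\omega_\alpha$.

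For an integer $T$, let $D_T\ge2$ bound the degrees of all $a_\omega$ with $\omega\in\mathcal R+\sum_\alpha\{0,\dots,T+1\}\omega_\alpha$. For each $T$ there are an ergodic $G$-space and a $K$-invariant set $A$ with
\begin{equation}\label{eq:slow}
0<m(A)\le\frac1{TD_T},\qquad m(B_DA)\le D^{1-\eta}m(A)\quad(2\le D\le D_T).
\end{equation}
All constants below are independent of $T$.

\subsubsection*{First step: an almost $P$-invariant measure}

Choose independently and uniformly a point $s\in A$, integers $t_\alpha\in\{2,\dots,T+1\}$ and an element $\omega_0\in\mathcal R$. Put
\[
\omega=\omega_0+\sum_\alpha t_\alpha\omega_\alpha,\qquad z=a_\omega s,
\]
and let $\nu_T$ be the law of $z$. We have
\begin{equation}\label{eq:almost}
\|b\nu_T-\nu_T\|_{TV}\longrightarrow0\qquad(b\in P).
\end{equation}
Indeed, $S(\fo)$ preserves $\nu_T$. For $b=a_{\omega'}$, note that $\omega$ is uniform on a F\o lner set of the cocharacter lattice. For unipotent $b$, we have $a_\omega^{-1}ba_\omega\in K$ once all the $t_\alpha$ are large. These elements generate $P$.

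\subsubsection*{Second step: recurrence transverse to every parabolic}

Take the irreducible representation whose highest weight $\chi$ is the fundamental weight attached to $\alpha$. Let $e_0$ be a highest weight vector; the stabiliser of its line is $P_\alpha$. Let $e_1^*$ be the coordinate along the one-dimensional weight space of weight $\chi-\alpha$, and put
\[
\psi_\alpha(g)=e_1^*(g^{-1}e_0).
\]
Then $\psi_\alpha$ vanishes on $P_\alpha$, and $|\psi_\alpha|$ is left $P_\alpha(\fo)$-invariant. Moreover
\begin{equation}\label{eq:psi}
\psi_\alpha(aga^{-1})=\alpha(a)^{-1}\psi_\alpha(g)\qquad(a\in S).
\end{equation}

\begin{claim}\label{cl:generic}
If $g\notin P_\alpha$, then $\psi_\alpha(gb^{-1})\ne0$ for almost every $b\in P(\fo)$.
\end{claim}

\begin{proof}
The span $M$ of $Pg^{-1}e_0$ is a $P$-module that strictly contains the line of $e_0$. Choose a weight vector $e\in M$ whose image modulo $e_0$ is a nonzero $P$-eigenvector. Some simple root operator sends $e$ to a nonzero multiple of $e_0$, so $e$ has weight $\chi-\beta$ with $\beta\in\Delta$. This forces $\beta=\alpha$. Hence $b\mapsto e_1^*(bg^{-1}e_0)$ is a nonzero regular function on the connected group $P$.
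\end{proof}

\begin{claim}\label{cl:returns}
There is $c>0$ such that, for all large $T$, one can couple $z$ with random elements $g_\alpha\in K$, $\alpha\in\Delta$, so that:
\begin{enumerate}
\item each $g_\alpha z$ has law $\nu_T$;
\item with probability at least $c$, we have $|\psi_\alpha(g_\alpha)|\ge c$ for every $\alpha$.
\end{enumerate}
\end{claim}

\begin{proof}
\textbf{Construction.} Fix $\alpha$ and write $a=a_{\omega_\alpha}$, $t=t_\alpha$. The compact groups $\oN^j=a^{-j}\oN_\alpha(\fo)a^j$ increase with $j\in\mathbb Z$, each with the same index $\iota>1$ in the next. Also $\deg a^j\asymp\iota^j$ for $j\ge0$.

Put $y=a^ts$. Choose $\bar n=\bar n_\alpha$ according to the normalised Haar measure on
\[
\{\bar n\in\oN^{-1}:\bar ny\in a^tA\}.
\]
This set is open and nonempty. We make these choices independently for different $\alpha$, given $s$ and the $t_\alpha$. Given $t$, the point $y$ is uniform in $a^tA$. The point $\bar ny$ is obtained by resampling $y$ in its $\oN^{-1}$-orbit, so it is also uniform in $a^tA$.

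The cocharacter $\omega'=\omega-t\omega_\alpha$ is dominant, so $g_\alpha=a_{\omega'}\bar na_{\omega'}^{-1}$ lies in $K$. Since $z=a_{\omega'}y$ and $g_\alpha z=a_{\omega'}\bar ny$, part (1) holds. Since $\langle\alpha,\omega'\rangle=\langle\alpha,\omega_0\rangle$ is bounded, \eqref{eq:psi} gives $|\psi_\alpha(g_\alpha)|\asymp|\psi_\alpha(\bar n_\alpha)|$. It remains to bound the latter from below.

\medskip
\textbf{The elements $\bar n_\alpha$ are often not too small.} For $j\ge0$, let $\phi_j(s)$ be the number of cosets $\oN^0n\subset\oN^j$ with $ns\in A$. Thus $\phi_j$ is $\iota^j$ times the average of $1_A$ over $\oN^j$, and $\phi_0=1$ on $A$. Taking conditional expectations gives
\begin{equation}\label{eq:phi}
\EE\,\phi_T^{-1}=\frac{m(\oN^TA)}{\iota^Tm(A)},\qquad \EE\,\frac{\phi_j}{\phi_{j-1}}\le\iota.
\end{equation}
By \eqref{eq:slow} we have $m(\oN^TA)=m(\oN^0a^TA)\ll\iota^{(1-\eta)T}m(A)$. So $\phi_T\ge\iota^{\eta T/2}$ with probability $1-o(1)$.

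Put $\ell_j=\log(\phi_j/\phi_{j-1})\ge0$. Given $s$ and $t$, the probability that $\bar n\in\oN^{-2}$ is $\phi_{t-2}/\phi_{t-1}$. So, given $s$, the event $\mathcal E_\alpha=\{\bar n_\alpha\notin\oN^{-2}\}$ has probability
\[
p_\alpha(s)=\frac1T\sum_{j=1}^T(1-e^{-\ell_j}).
\]
For $R\ge1$ and $\ell\ge0$ we have $\ell\le(R+1)(1-e^{-\ell})+Re^{-R}e^\ell$. Therefore
\[
\frac1T\log\phi_T\le(R+1)p_\alpha(s)+Re^{-R}\cdot\frac1T\sum_{j=1}^Te^{\ell_j}.
\]
By \eqref{eq:phi}, the last average is at most $4r\iota$ outside probability $1/(4r)$. Fix $R$ with $4r\iota Re^{-R}\le\frac\eta4\log\iota$. We obtain $c_1>0$ such that $p_\alpha(s)\ge c_1$ outside probability $1/(2r)$, for large $T$. The events $\mathcal E_\alpha$ are independent given $s$, so
\begin{equation}\label{eq:all}
\PP\Bigl[\bigcap_\alpha\mathcal E_\alpha\Bigr]\ge c_1^r/2.
\end{equation}

\medskip
\textbf{They are in general position.} For $i=1,2$, the group $I_i=K\cap a^iKa^{-i}$ has the Iwahori factorisation $I_i=P_\alpha(\fo)\oN^{-i}$. The set $a^tA$ is $P_\alpha(\fo)$-invariant. Multiply $\bar n$ on the left by an independent uniform element of $P_\alpha(\fo)$, and call the result $g$. Given $y$ and $t$, it is uniform in $\{g\in I_1:gy\in a^tA\}$.

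For $b\in P(\fo)$, the pairs $(y,g)$ and $(by,gb^{-1})$ have the same law. So the law of $g$ is right $P(\fo)$-invariant. Moreover $|\psi_\alpha(g)|=|\psi_\alpha(\bar n)|$, and $\mathcal E_\alpha$ is the event $g\in I_1\setminus I_2$.

The set $I_1\setminus I_2$ is compact, right $P(\fo)$-invariant and disjoint from $P_\alpha$. On it, the Haar measure of $\{b:|\psi_\alpha(gb^{-1})|\le c_2\}$ is upper semicontinuous in $g$. By Claim~\ref{cl:generic} it decreases to $0$ as $c_2\to0$, and by Dini's theorem it does so uniformly. Hence, for a small enough $c_2>0$,
\[
\PP\bigl[\mathcal E_\alpha\text{ and }|\psi_\alpha(\bar n_\alpha)|\le c_2\bigr]\le c_1^r/(4r).
\]
Together with \eqref{eq:all}, this proves (2).
\end{proof}

\subsubsection*{Third step: passing to the limit}

Let $\mu$ be the probability measure on $G$ with density proportional to $\deg^{-2}$. Let $f=f_T$ be the density of $\mu*m_K*\nu_T$ with respect to $m$. It is bounded and $K$-invariant, and it is positive on $GA$. Submultiplicativity of the degree gives $f(gx)\le(\deg g)^2f(x)$.

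For fixed $D$, the measure $f\,dm$ gives mass at least $\mu(B_D)$ to $B_DB_{D_T}A$. By \eqref{eq:slow}, this set has $m$-measure $O_D(1/T)$. The Cauchy--Schwarz inequality then gives
\begin{equation}\label{eq:sqrt}
\int\sqrt{f_T}\,dm\longrightarrow0.
\end{equation}

Let $W$ be the space of left $K$-invariant functions $w:G\to(0,\infty)$ with $w(e)=1$ and $w(gh)\le(\deg g)^2w(h)$. It is compact and metrisable under pointwise convergence. The group $G$ acts on it continuously by $(gw)(h)=w(hg)/w(g)$. The formula
\[
\Psi_T(x)(g)=f(gx)/f(x)
\]
defines an equivariant map $\Psi_T:GA\to W$.

Along a subsequence, $(\Psi_T(z),(g_\alpha)_\alpha)$ converges in law to a random element $(w,(g_\alpha)_\alpha)$ of $W\times K^\Delta$. By \eqref{eq:almost}, the law $\lambda$ of $w$ is $P$-invariant. By Claim~\ref{cl:returns}, each $g_\alpha w$ has law $\lambda$, and
\begin{equation}\label{eq:transverse}
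\PP[\,g_\alpha\notin P_\alpha\text{ for every }\alpha\,]\ge c.
\end{equation}

Since $G=KP$, the measures $(\Psi_T)_*(f\,dm)$ converge to $\mu*\lambda=m_K*\lambda=\bar\lambda$. For $\chi\in C(W)$, invariance of $m$ gives in the limit
\[
\int\chi(g^{-1}w)\,d\bar\lambda(w)=\int\chi(w)\,w(g)\,d\bar\lambda(w).
\]
So $w(g)$ is the Radon--Nikodym cocycle of $\bar\lambda$. By Theorem~\ref{thm:oh} and \eqref{eq:sqrt},
\begin{equation}\label{eq:notinv}
\int\sqrt{w(g)}\,d\bar\lambda(w)=\lim_T\int\sqrt{f(gx)f(x)}\,dm(x)\le\xi(g).
\end{equation}

Take the ergodic decomposition of $\bar\lambda$ \cite{GS}. It is given by a $G$-invariant Borel map $w\mapsto\mathbf e(w)$, and the components $\bar\lambda_{\mathbf e}$ have the same cocycle. For almost every $\mathbf e$, the conditional measure $\lambda_{\mathbf e}$ of $\lambda$ is $P$-invariant and $\bar\lambda_{\mathbf e}=m_K*\lambda_{\mathbf e}$.

On a $G$-invariant component, $w(g)=1$ almost everywhere. By \eqref{eq:notinv} such components have total mass at most $\xi(g)$ for every $g$, hence mass zero. So for almost every $\mathbf e$, Theorem~\ref{thm:nz} gives a root $\alpha$ and an equivariant map to $G/P_\alpha$ sending $\lambda_{\mathbf e}$ to the identity coset. Conditionally on $\mathbf e(w)=\mathbf e$, both $w$ and $g_\alpha w$ have law $\lambda_{\mathbf e}$. Both are sent to the identity coset, so $g_\alpha\in P_\alpha$ almost surely. This contradicts \eqref{eq:transverse} and proves Proposition~\ref{prop:step}.\qed

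\section{Typical fibres}\label{sec:typical}

\subsection{Preparation and notation}

We return to $X=\bG(F)\backslash\bG(\A)$. Call a finite place $\fp$ \emph{good} if the closure of $\bG$ in $\mathrm{SL}_n$ over the integers of $F_\fp$ is a Chevalley group scheme, and its group $K$ of integral points is a direct factor of $U_0$. By Chebotarev's theorem there are infinitely many good places.

Fix a good place, and write $\bG(\A)=\cH\times G$ with $G=\bG(F_\fp)$. Constants may now depend on $\fp$. We give $K$ volume one. The set $X_Q$ is $K$-invariant. By strong approximation, $G$ acts ergodically on $X$. We apply the preceding sections to this right action by means of $g\mapsto g^{-1}$.

Let $\Omega\subset\cH$ be a Borel set of positive measure whose elements have height at most $Q$, and put $\cK=\cK_{\Omega\times K}$. This kernel is $K$-invariant in each variable. From now on $\PP$ and $\EE$ refer to the normalised product measure on $X\times\Omega$.

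\begin{definition}[Fibres]\label{def:fibre}
Let $\Lambda_x$ be the stabiliser of $x\in X$ in $\bG(\A)$. It is a conjugate of $\bG(F)$, so it projects injectively to $\cH$. For a compact open subgroup $J<G$ put
\[
\Lambda_x(J)=\{\delta_\cH:\delta=(\delta_\cH,\delta_G)\in\Lambda_x,\ \delta_G\in J\}.
\]
This is a discrete subgroup of $\cH$. The \emph{$J$-class} of $(x,h)\in X\times\Omega$ is $\{x\}\times(\Lambda_x(J)h\cap\Omega)$, and $n_J(x,h)$ is its cardinality.
\end{definition}

Directly from the definitions,
\begin{equation}\label{eq:fibre}
n_K(x,h)=\cK(x,xh),\qquad n_J(xg,h)=n_{gJg^{-1}}(x,h)\quad(g\in G).
\end{equation}

\begin{lemma}[Splitting]\label{lem:split}
Let $E$ be a Borel union of $J$-classes, and let $M\ge1$. A Borel subset of $E$ that contains at most a fraction $1/M$ of each class has probability at most $\PP[E]/M$. In particular, for $J'\le J$,
\[
\PP\Bigl[E\cap\Bigl\{n_{J'}<\frac{n_J}{M[J:J']}\Bigr\}\Bigr]\le\frac{\PP[E]}M.
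\]
\end{lemma}

\begin{proof}
The first statement follows by fixing $x$ and integrating over $\Lambda_x(J)\backslash\cH$. For the second, note that a $J$-class is a union of at most $[J:J']$ classes for $J'$.
\end{proof}

\begin{lemma}[Trivial bounds]\label{lem:trivial}
There is $C_0$ such that $n_K\le Q^{C_0}$ on $X_Q\times\Omega$ for $Q\ge2$. If $Q$ is large and $q^j\ge Q^7$, then $n_{K_j}=1$ on $X_Q\times\Omega$.
\end{lemma}

\begin{proof}
Write $x=\bG(F)g$ with $\|g\|\le Q$. An element of the class corresponds to $\gamma\in\bG(F)$ with $g^{-1}\gamma g\in\Omega\Omega^{-1}\times K$, so $\|\gamma\|\le Q^4$. There are $Q^{O(1)}$ such $\gamma$.

At level $K_j$, an entry of $\gamma-1$ has absolute value at most $Q^2q^{-j}$ at $\fp$. The product of its other absolute values is $O(Q^4)$. By the product formula it vanishes.
\end{proof}

\subsection{Deepening the level}

The next lemma replaces the index in Lemma~\ref{lem:split} by a power of its logarithm, for suitable pairs of groups.

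\begin{lemma}\label{lem:digit}
Suppose that $|\Omega|\le q^{-\ell}$ with $\ell\ge1$. Let $t\in G$, and let $J$ be a compact open subgroup contained in $tZ_\ell Kt^{-1}$. Then
\[
\PP\bigl[n_{J\cap tKt^{-1}}<n_J/\ell^4\bigr]\ll1/\ell .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:fibre} and the invariance of $m$, we may assume $t=e$. Call the $(J\cap K)$-classes \emph{subclasses}. The function $n_K$ is constant on each of them. Let $\tau(x,h)$ be the number of subclasses of the $J$-class of $(x,h)$ on which $n_K\ge n_K(x,h)$.

Let $h'=\delta_\cH h$ belong to this class. Since $x\delta=x$, we have $xh'=xh\delta_G^{-1}$. The subclass of $h'$ is determined by the coset $\delta_G^{-1}K$, which equals $uK$ for a unique $u\in Z_\ell/Z_0$. Moreover $n_K(x,h')=\cK(x,xhu)$. Therefore $\tau(x,h)\le\tau'(x,xh)$, where
\[
\tau'(x,y)=\#\{u\in Z_\ell/Z_0:\cK(x,yu)\ge\cK(x,y)\}.
\]
The function $\tau'$ is $K$-invariant in $x$. Replacing $x$ by $xk$ and averaging over $k\in K$ gives
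\[
|\Omega|\,\EE\,\tau\le\int_X\int_X\tau'(x,y)\,\cK(x,y)\,dm(y)\,dm(x).
\]
Fix $x$. The sets $A_i=\{y:\cK(x,y)\ge i\}$, $i\ge1$, are $K$-invariant, and $\sum_im(A_i)=|\Omega|\le q^{-\ell}$. We have
\[
\tau'(x,y)\,\cK(x,y)\le\sum_u\min\{\cK(x,y),\cK(x,yu)\}=\sum_i\sum_u1_{A_i}(y)1_{A_i}(yu).
\]
By Lemma~\ref{lem:oh}(1), the integral of this over $y$ is $O(\ell^2|\Omega|)$. So $\EE\,\tau\ll\ell^2$, and $\PP[\tau>\ell^3]\ll1/\ell$.

In each $J$-class at most $\ell^3$ subclasses have $\tau\le\ell^3$, because the one with the least value of $n_K$ counts all the others. Those among them with fewer than $n_J/\ell^4$ elements fill at most a fraction $1/\ell$ of the class. Lemma~\ref{lem:split} concludes the proof.
\end{proof}

\begin{lemma}\label{lem:chain}
There is an even integer $c_0\ge0$ with the following property. For all even $j\ge\ell>c_0$ there are $t_1,\dots,t_d\in G$ such that
\[
K_j\subset t_iZ_\ell Kt_i^{-1}\quad(1\le i\le d),\qquad K_j\cap\bigcap_it_iKt_i^{-1}\subset K_{j+\ell-c_0}.
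\]
\end{lemma}

\begin{proof}
Let $t=\theta^\vee(\varpi^{(j+\ell)/2})$. Write an element of $K_j$ as a product of elements of $S\cap K_j$ and of the groups $u_\beta(\varpi^j\fo)$, with the factor $u_\theta$ first. For $\beta\ne\theta$ we have $\langle\beta,\theta^\vee\rangle\le1$. As $j\ge\ell$, conjugation by $t^{-1}$ keeps every factor but the first in $K$. It maps $u_\theta(\varpi^j\fo)$ onto $Z_\ell$.

So $K_j\subset tZ_\ell Kt^{-1}$, and an element of $K_j$ lies in $tKt^{-1}$ exactly when its $\theta$-coordinate lies in $\varpi^{j+\ell}\fo$.

There is a $K$-equivariant isomorphism $K_j/K_{j+\ell}\cong\mathfrak g(\fo/\varpi^\ell)$. Under it, this condition is the vanishing of the linear $\theta$-coordinate. The adjoint representation is irreducible in characteristic zero, and $K$ is Zariski dense. So there are $k_1,\dots,k_d\in K$ and an even $c_0$, depending only on $G$, such that the translates of this coordinate by the $k_i$ span a lattice containing $\varpi^{c_0}\mathfrak g(\fo)^*$. Take $t_i=k_it$.
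\end{proof}

\begin{proposition}[Typical fibres are small]\label{prop:typical}
Let $0<\eps<1$, and let $Q$ be large in terms of $\eps$. If $|\Omega|\le Q^{-\eps}$, then
\[
\PP\bigl[n_K\ge Q^{(d+1)\eps}\bigr]\le\tfrac1{64}.
\]
\end{proposition}

\begin{proof}
Let $\ell$ be the largest even integer with $q^\ell\le Q^\eps$. We have $[K:K_\ell]\ll Q^{d\eps}$. By Lemma~\ref{lem:split}, $n_K\ll\ell Q^{d\eps}n_{K_\ell}$ outside probability $1/\ell$.

For even $j\ge\ell$, intersect $K_j$ successively with the $d$ groups $t_iKt_i^{-1}$ of Lemma~\ref{lem:chain}, applying Lemma~\ref{lem:digit} each time. This gives $n_{K_j}\le\ell^{4d}n_{K_{j+\ell-c_0}}$ outside probability $O(1/\ell)$.

Starting from $j=\ell$, after $O(1/\eps)$ rounds we reach $q^j\ge Q^7$. By Lemma~\ref{lem:trivial},
\[
n_K\ll Q^{d\eps}\ell^{O(1/\eps)}
\]
outside probability $O(1/(\eps\ell))+m(X\setminus X_Q)$. This probability tends to $0$ as $Q\to\infty$, and $\ell\ll\log Q$.
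\end{proof}

\section{From typical fibres to the second moment}\label{sec:moment}

We keep the notation of Section~\ref{sec:typical}. For $\Omega\subset\cH$, let $\cN(\Omega)$ be the norm of $\cK_{\Omega\times K}$ in $L^2(X_Q\times X)$.

\begin{proposition}\label{prop:small}
There is $C_1$ with the following property. If $0<\eps<1$, the elements of $\Omega\subset\cH$ have height at most $Q\ge2$, and $|\Omega|\le Q^{-\eps}$, then $\cN(\Omega)^2\ll_\eps Q^{C_1\eps}|\Omega|$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:trivial} we may assume that $Q$ is large. Put $L=\log Q$ and $N_0=Q^{(d+1)\eps}$.

\medskip
\textbf{Step 1: an extremal subset.} Let $\Theta$ be the supremum of $\cN(\Omega')^2/|\Omega'|$ over the subsets $\Omega'\subset\Omega$ of positive measure. It is finite by Lemma~\ref{lem:trivial}. We will bound $\Theta$, and may assume $\Theta\ge1$. Replace $\Omega$ by a subset with $\cN(\Omega)^2\ge\Theta|\Omega|/2$, and define the fibres using this subset.

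Put $n=n_K1_{X_Q}$. For $\Omega'\subset\Omega$, the integral of $n$ over $X\times\Omega'$ is the inner product of $\cK_{\Omega'\times K}$ and $\cK_{\Omega\times K}$ on $X_Q\times X$. Hence
\begin{equation}\label{eq:extremal}
\Theta/2\le\EE\,n\le\Theta,\qquad\EE[n1_{\Omega'}]\le\Theta\sqrt{|\Omega'|/|\Omega|}.
\end{equation}
Let $\Omega''$ be the set of $h$ for which $m\{x:n_K(x,h)\ge N_0\}\ge\frac14$. Proposition~\ref{prop:typical} gives $|\Omega''|\le|\Omega|/16$. By \eqref{eq:extremal},
\[
\EE[n1_{\Omega\setminus\Omega''}]\ge\Theta/4.
\]

\medskip
\textbf{Step 2: a dominant scale.} Since $n\le Q^{C_0}$, there is a power of two $N\le Q^{C_0}$ for which $E=\{n\ge N\}$ satisfies
\[
N\,\PP[E\cap\{h\notin\Omega''\}]\gg\Theta/L.
\]
The set $E$ is a union of $K$-classes, and its slices $E_h\subset X$ are $K$-invariant. The $h$ with $m(E_h)\le Q^{-C_0-1}$ contribute at most $1/Q$ to the left side, which is negligible.

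A second dyadic pigeonhole gives $\sigma\gg Q^{-C_0-1}$ and a set $\Omega_1\subset\Omega\setminus\Omega''$, of relative measure $\beta$ in $\Omega$, such that
\begin{equation}\label{eq:scale}
m(E_h)\ge\sigma\quad(h\in\Omega_1),\qquad N\sigma\beta\gg\Theta/L^2.
\end{equation}
By Markov's inequality and \eqref{eq:extremal},
\begin{equation}\label{eq:markov}
\PP[E]\le\Theta/N\ll L^2\sigma\beta.
\end{equation}

\medskip
\textbf{Step 3: spreading.} Apply Theorem~\ref{thm:cover} with $\eta=\eps$ and $D=C_\eps\sigma^{-1-\eps}$. Let $\mathcal G$ be a set of representatives for $K\backslash B_D$. Then $\#\mathcal G\ll_\eps DL^r$, and
\begin{equation}\label{eq:half}
m\Bigl(\bigcup_{g\in\mathcal G}E_hg\Bigr)\ge\frac12\qquad(h\in\Omega_1).
\end{equation}
Put $M=C'D\sigma L^{r+2}$, with $C'\ge1$ to be chosen in terms of $\eps$. For $g\in\mathcal G$ let
\[
E^g=E\cap\bigl\{n_{K\cap gKg^{-1}}<N/(MD)\bigr\}.
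\]
Since $\deg g\le D$, Lemma~\ref{lem:split} gives $\PP[E^g]\le\PP[E]/M$. If $(x,h)\in E\setminus E^g$, then by \eqref{eq:fibre}
\[
n_K(xg,h)=n_{gKg^{-1}}(x,h)\ge N/(MD).
\]

Suppose that $N/(MD)\ge N_0$, and let $h\in\Omega_1$. As $h\notin\Omega''$, the union of the sets $(E_h\setminus E_h^g)g$ has measure less than $\frac14$. By \eqref{eq:half} we get $\sum_gm(E^g_h)\ge\frac14$. Integrating over $\Omega_1$ and using \eqref{eq:markov},
\[
\frac\beta4\le\frac{\#\mathcal G\cdot\PP[E]}M\ll_\eps\frac{DL^{r+2}\sigma\beta}M=\frac\beta{C'}.
\]
This is false for large $C'$. So $N<N_0MD$, and \eqref{eq:scale} gives
\[
\Theta\ll L^2N\sigma\ll_\eps N_0(D\sigma)^2L^{r+4}\ll_\eps Q^{(d+1)\eps}\,Q^{2(C_0+1)\eps}L^{r+4}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:moment}]
First let $\Omega\subset\cH$ have any measure. Cut it into at most $1+Q^\eps|\Omega|$ pieces of measure at most $Q^{-\eps}$. Proposition~\ref{prop:small}, the triangle inequality and Cauchy--Schwarz give
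\[
\cN(\Omega)^2\ll_\eps Q^{C_1\eps}|\Omega|\,(1+Q^\eps|\Omega|).
\]
After renaming $\eps$, this proves the theorem for sets of the form $\Omega\times K$, with a constant depending on the good place.

Now let $\Omega$ and $U$ be as in the theorem. Fix $k\ge1/\eps$ good places outside $\Sigma$ with distinct residue characteristics. Their first congruence subgroups are pro-$p$ groups for distinct primes $p$. So the intersection of $U$ with their product is the product of its intersections with the factors. The indices of these intersections therefore multiply to at most $V$. Hence one of the $k$ places satisfies
\[
[K:K\cap U]\ll_\eps V^{1/k}\le Q^\eps.
\]
At this place the components of $\Omega$ lie in $K$, so $\Omega K$ is the product of $K$ with a subset of $\cH$. Its elements have height at most $Q$, and $|\Omega K|\le[K:K\cap U]\,|\Omega|$. Since $\cK_\Omega\le\cK_{\Omega K}$, the theorem follows.
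\end{proof}

\section{Lattice points and multiplicities}\label{sec:spectral}

Give $U_0$ volume one. Then $Y=\Gamma_U\backslash G_\infty=X/U$ has volume $V$. Let $Y_Q\subset Y$ be the image of $\Gamma\cdot\{g\in G_\infty:\|g\|\le Q\}$. Its preimage in $X$ lies in $X_{CQ}$ for a fixed $C$. Write $R$ for the right regular representation on $L^2(Y)$.

\begin{corollary}\label{cor:hs}
Let $Q\ge\max\{2,V\}$. Let $f$ be a Borel function on $G_\infty$ with $|f|\le Q$, supported in $\{\|g\|\le Q\}$. Then
\[
\|1_{Y_Q}R(f)\|_{\HS}^2\ll_\eps Q^\eps\bigl(1+\|f\|_1^2+V\|f\|_2^2\bigr).
\]
\end{corollary}

\begin{proof}
For $E\subset G_\infty$, the operator $R(1_E)$ has the same Hilbert--Schmidt norm as convolution with $V1_{E\times U}$ on $X$, and the same holds after truncation. As $|E\times U|=|E|/V$, Theorem~\ref{thm:moment} gives the bound $Q^\eps(|E|^2+V|E|)$ for $f=1_E$.

The kernel of $R(f)$ is dominated by that of $R(|f|)$. The support has volume at most $O(Q^C)$ for some $C\ge1$. Split the region where $|f|\ge Q^{-C-1}$ into $O(\log Q)$ dyadic level sets and apply the bound to each. The remaining part contributes $O(Q^\eps)$.
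\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Fix a small ball $O$ about the identity of $G_\infty$. Let $E=\{g:\|\kappa(g)-H/2\|\le C\}$ for a large constant $C$, so that $|E|\ll e^{\rho(H)}$.

Suppose that $\|\kappa(\gamma)-H\|\le1$ and $x\in O$. By the Cartan decomposition, $x^{-1}\gamma x=g_1g_2$ with each $\kappa(g_i)$ at bounded distance from $H/2$. For $u\in O$, both $g_1u$ and $u^{-1}g_2$ lie in $E$. Hence $(1_E*1_E)(x^{-1}\gamma x)\gg1$.

Let $Y_O$ be the image of $\Gamma O$ in $Y$. Summing over the cosets of $\Gamma_U$ in $\Gamma$, the sum in the theorem is
\[
\ll\int_{Y_O}\sum_{\gamma\in\Gamma_U}(1_E*1_E)(x^{-1}\gamma x)\,dx\le\|1_{Y_O}R(1_E)\|_{\HS}\,\|1_{Y_O}R(1_{E^{-1}})\|_{\HS}.
\]
Apply Corollary~\ref{cor:hs} with $Q=V(2e^{\|H\|})^{O(1)}$.
\end{proof}

\begin{proposition}\label{prop:local}
Let $\pi\in\widehat G_\infty$ and $\eps>0$. Then $\pi$ has an open neighbourhood $\mathcal O$ in the Fell topology such that
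\[
\sum_{\pi'\in\mathcal O}\mult(\pi',U)\ll_{\pi,\eps}V^{2/p(\pi)+\eps}.
\]
\end{proposition}

\begin{proof}
Suppose first that $p(\pi)>2$. Choose $2<p_0<p_1<p(\pi)$ with $2/p_0<2/p(\pi)+\eps/2$.

\medskip
\textbf{A test function at one scale.} We claim that there is $f\in C_c^\infty(G_\infty)$ with $\|f\|_1=1$ and
\begin{equation}\label{eq:test}
\varrho<1,\qquad\|\pi(f)\|>\varrho^{2/p_0},
\end{equation}
where $\varrho$ is the norm of convolution by $|f|$ on $L^2(G_\infty)$.

Some matrix coefficient $c$ of unit vectors lies outside $L^{p_2}$ for some $p_2>p_1$. So there are arbitrarily small $\tau$ for which $\{|c|\ge\tau\}$ contains a bounded set $E$ of volume $\tau^{-p_1}$. The function $f=|E|^{-1}(\bar c/|c|)1_E$ satisfies $\|\pi(f)\|\ge\tau$.

The Kunze--Stein inequality \cite{Co} gives $\varrho\ll_s\|f\|_s=\tau^{p_1(1-1/s)}$ for $1\le s<2$. Choose $s$ with $2p_1(1-1/s)>p_0$, and then $\tau$ small. This gives \eqref{eq:test}. The conditions are open in $L^1$, so $f$ may be taken smooth.

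Let $\mathcal O$ be the set of $\pi'$ with $\|\pi'(f)\|>\varrho^{2/p_0}$. It is open, since the norm is lower semicontinuous on the dual. Constants may now depend on $f$.

\medskip
\textbf{Amplification.} Let $j\ge1$ be minimal with $\varrho^{4j}\le1/V$, and put $\Phi=(f^**f)^{*j}$. Then
\[
\|\Phi\|_1\le1,\qquad\|\Phi\|_\infty\le\|f\|_\infty,\qquad V\|\Phi\|_2^2\le V\varrho^{4j-2}\|f\|_2^2\ll1,
\]
and $\Phi$ is supported in a set of height $(2V)^{O(1)}$. For $\pi'\in\mathcal O$ we have
\[
\|\pi'(\Phi)\|=\|\pi'(f)\|^{2j}\gg V^{-1/p_0}.
\]
Decompose the cuspidal subspace into irreducibles. In each summand belonging to $\mathcal O$, choose a unit vector $\phi$ with $\|R(\Phi)\phi\|\gg V^{-1/p_0}$. These vectors are orthonormal.

Each $R(\Phi)\phi$ is $R(f^*)$ applied to a cusp form of norm at most one. By Lemma~\ref{lem:cusp}, for $Q$ a large enough fixed power of $2V$, we still have $\|1_{Y_Q}R(\Phi)\phi\|\gg V^{-1/p_0}$. Corollary~\ref{cor:hs} gives $\|1_{Y_Q}R(\Phi)\|_{\HS}^2\ll V^{\eps/2}$. So the number of vectors is $O(V^{2/p_0+\eps/2})$.

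\medskip
If $p(\pi)=2$, take any $f\in C_c^\infty(G_\infty)$ with $\|\pi(f)\|>1$, and let $\mathcal O=\{\pi':\|\pi'(f)\|>1\}$. The same argument with $\Phi=f$ gives the bound $V^{1+\eps}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:density}]
Fix $p$. By Lemma~\ref{lem:compact}, the representations in the sum lie in a quasi-compact set on which $p(\pi)\ge p$. Cover it by finitely many neighbourhoods from Proposition~\ref{prop:local}. For uniformity in $p$, it is enough to treat a finite $\eps$-dense set of values of $2/p$ in $(0,1]$ that includes $1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hecke}]
Let $B\subset G_\infty$ be the set of elements moving the base point of $G_\infty/K_\infty$ by at most $1/(2T)$. For $\phi\in E_T$ and $b\in B$ we have $\|R(b)\phi-\phi\|\le\frac12\|\phi\|$. So the operator of averaging over $B$, which preserves $E_T$ and commutes with $T_g$, has an inverse of norm at most $2$ on $E_T$. Apply Theorem~\ref{thm:moment} to $\Omega=B\times UgU$, whose measure is $\asymp T^{-s}\,\#(UgU/U)/V$, and divide by $|\Omega|^2$.
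\end{proof}

\appendix

\section{Cusp forms and bounded sets of representations}

The first lemma is the usual proof that cusp forms decay, keeping track of the index.

\begin{lemma}\label{lem:cusp}
There are $C,c>0$ such that, for $f\in C_c^\infty(G_\infty)$ and cuspidal $\phi\in L^2(Y)$,
\[
\|1_{Y\setminus Y_Q}R(f)\phi\|\ll_fV^CQ^{-c}\|\phi\|.
\]
\end{lemma}

\begin{proof}
We may assume that $\Gamma$ is not cocompact and that $V^CQ^{-c}$ is small. By reduction theory \cite[Ch.~4]{PR}, a point $y\in Y$ has the form $\Gamma_U\gamma\zeta s$. Here $\gamma\in\Gamma$, the element $\zeta$ lies in a fixed finite subset of $\bG(F)$, and $s$ lies in a fixed Siegel set. If $y\notin Y_Q$, then $\|s\|\gg Q$. So some simple rational root takes a value $\gg Q^c$ on the torus part of $s$. Let $N$ be the group of real points of the unipotent radical of the corresponding maximal rational parabolic subgroup.

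The lattice $(\gamma\zeta)^{-1}\Gamma_U\gamma\zeta\cap N$ has index at most $V$ in the fixed lattice $\zeta^{-1}\Gamma\zeta\cap N$. So it has coset representatives of word length at most $V$. It therefore has a fundamental domain in $N$ on which $\|\log n\|\ll V^C$. On this domain, $u=s^{-1}ns$ satisfies $\|\log u\|\ll V^CQ^{-c}$.

The function $\phi'=R(f)\phi$ is cuspidal, so the average of $\phi'(yu)$ over the domain vanishes. For a compact set $E$ depending on $f$, we have
\[
|\phi'(y)-\phi'(yu)|\ll_f\|\log u\|\cdot(R(1_E)|\phi|)(y).
\]
Hence $|\phi'|\ll_fV^CQ^{-c}R(1_E)|\phi|$ outside $Y_Q$. Take $L^2$-norms.
\end{proof}

\begin{lemma}\label{lem:compact}
Let $p\ge2$ and $R_0>0$. The set of $\pi\in\widehat G_\infty$ with $p(\pi)\ge p$ and with infinitesimal character of norm at most $R_0$ is quasi-compact.
\end{lemma}

\begin{proof}
We use the Langlands classification in terms of lowest $K_\infty$-types \cite[\S\S6.5--6.6]{Vo}. Let $I(\delta,\nu)$ be induced from a discrete series $\delta$ of a standard cuspidal parabolic subgroup, with $\operatorname{Re}\nu$ dominant. Its lowest $K_\infty$-types do not depend on $\nu$ and have multiplicity one. The subquotient $J(\delta,\nu,\tau)$ containing a lowest type $\tau$ is a Langlands quotient whose parameter has real part $\operatorname{Re}\nu$. Every irreducible admissible representation is of this form.

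For unitary $J$, the asymptotics of the matrix coefficients of Langlands quotients \cite[Ch.~VII--VIII]{Kn} give
\begin{equation}\label{eq:p}
1-\frac2{p(J)}=\max_{0\ne H\in\overline{\mathfrak a^+}}\frac{\operatorname{Re}\nu(H)}{\rho(H)}.
\end{equation}

Let $\pi_i=J(\delta_i,\nu_i,\tau_i)$ be a sequence in our set. The infinitesimal characters are bounded. So after passing to a subsequence, the parabolic subgroup, $\delta_i=\delta$ and $\tau_i=\tau$ are constant, and $\nu_i\to\nu$.

Let $e_\tau$ be the projection onto $\tau$. By multiplicity one, the function $\operatorname{tr}(e_\tau\pi_i(g)e_\tau)$ may be computed in $I(\delta,\nu_i)$. It therefore converges locally uniformly to the corresponding function for $\pi=J(\delta,\nu,\tau)$. The limit is positive definite, so $\pi$ is unitary and $\pi_i\to\pi$ in the Fell topology. By \eqref{eq:p}, $\pi$ belongs to our set. As $\widehat G_\infty$ is second countable, the set is quasi-compact.
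\end{proof}

\end{document}
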